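\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{ADC}{The Action Dimension Conjecture}

\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\cs}{\mathcal S}
\newcommand{\ca}{\mathcal A}
\newcommand{\ci}{\mathcal I}
\newcommand{\conf}{\widetilde{\mathcal C}}
\newcommand{\rH}{\overline H}
\newcommand{\ga}{\alpha}
\newcommand{\gb}{\beta}
\newcommand{\gs}{\sigma}
\newcommand{\gt}{\tau}
\newcommand{\gk}{\kappa}
\newcommand{\gD}{\Delta}
\DeclareMathOperator{\actdim}{actdim}
\DeclareMathOperator{\vk}{vk}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\cone}{Cone}
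\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\numberwithin{equation}{section}

\begin{document}
\title{Action dimensions and the mod 2 homology\\ of the nerve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study two classes of groups: 1) Artin groups and 2) graph products of fundamental groups of closed aspherical manifolds. We show that mod 2 homology of the nerve, in any degree, bounds the action dimension from below. This proves the Action Dimension Conjecture for all right-angled Artin groups, and for every Artin group satisfying the $K(\pi,1)$-Conjecture. For nerves of dimension other than two, we also prove the upper bounds conjectured by Davis, Le and Schreve, taking the manifolds in 2) to be PL.
\medskip

\noindent
\textbf{AMS classification numbers}. Primary: 20F36, 20F65, 57Q35. Secondary: 20J06, 57R65.
\end{abstract}

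\section*{Introduction}

For a discrete group $\Gamma$, the \emph{action dimension} $\actdim\Gamma$ is the least dimension of a contractible manifold on which $\Gamma$ acts properly. One bounds it from above by thickening a classifying space $B\Gamma$ to a manifold. One bounds it from below by the method of Bestvina, Kapovich and Kleiner \cite{bkk}, which applies the mod 2 van Kampen obstruction $\vk^n$ to a complex lying at infinity in $\Gamma$.

The groups in this paper are assembled along a finite simplicial complex $L$ of dimension $d$. The model case is the right-angled Artin group (RAAG) $A_L$ of a flag complex $L$. For it, Avramidi, Davis, Okun and Schreve \cite{ados} proved the following.
\begin{enumerate}[\upshape (i)]
\item If $\rH_d(L;\zz_2)\neq0$, then $\actdim A_L=2d+2$.
\item If $\rH_d(L;\zz_2)=0$ and $d\ne2$, then $\actdim A_L\le 2d+1$.
\end{enumerate}
These results were extended to general Artin groups by Davis and Huang \cite{dh} and by Le \cite{le}, and to graph products by Davis, Le and Schreve \cite{dls}. Two gaps remained.

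First, the known lower bounds apply to a cycle of degree $k<d$ only when it satisfies a combinatorial hypothesis, the ``$*$-condition.'' It is pointed out in \cite[\S\S5, 7]{ados} that removing this hypothesis would prove the following conjecture of Davis and Okun \cite{do01} for all RAAGs.

\begin{ADC}
If the $L^2$-Betti number $b^{(2)}_i(\Gamma)$ is nonzero, then $\actdim\Gamma\ge 2i$.
\end{ADC}

Second, the extensions of (ii) assume that $L$ embeds in a contractible $d$-complex ($L$ is ``EDCE''). For $d>0$ this forces $H^d(L;\zz)=0$, whereas $H_d(L;\zz_2)=0$ says only that $H^d(L;\zz)$ is finite of odd order. That the weaker assumption should suffice is conjectured in the Introduction of \cite{dls} and asked in \cite[Question 6.1]{dls}.

We close the first gap, and we close the second when $d\neq2$.
\medskip

\noindent
1) (\emph{Artin groups}). Let $A$ be an Artin group with nerve $L$. The $K(\pi,1)$-Conjecture asserts that its Salvetti complex is aspherical. This holds whenever $L$ is flag \cite{cd}, and a proof in general has been announced in the preprint \cite{oai}. We state the conjecture as a hypothesis wherever it is needed.

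\begin{thmA}[cf.\ Theorems \ref{t:artin} and \ref{t:lower}]\
\begin{enumerate}[\upshape (i)]
\item If $\rH_k(L;\zz_2)\ne0$ for some $k\geq 0$, then $\actdim A\ge 2k+2$.
\item If $\rH_d(L;\zz_2)=0$ and $d\ne2$, then the Salvetti complex of $A$ is homotopy equivalent to a $(2d+1)$-manifold.
\end{enumerate}
So, if $d\neq2$ and the $K(\pi,1)$-Conjecture holds for $A$, then $\actdim A=2d+2$ if and only if $\rH_d(L;\zz_2)\ne0$.
\end{thmA}

\noindent
2) (\emph{Graph products}). Let $G$ be the graph product, over a flag complex $L$, of the fundamental groups of closed aspherical $m$-manifolds $M_v$, $m\ge1$. By \cite{dls}, $\actdim G\le(m+1)(d+1)$. Write $|\gs|$ for the number of vertices of a simplex $\gs$. We allow $\gs=\emptyset$, whose link is $L$.

\begin{thmB}[cf.\ Theorems \ref{t:gp} and \ref{t:lower}]\
\begin{enumerate}[\upshape (i)]
\item If $\rH_k(\Lk\gs;\zz_2)\ne0$ for some simplex $\gs$ and some $k\ge0$, then \[\actdim G\ge m|\gs|+(m+1)(k+1).\]
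\item If $\rH_d(L;\zz_2)=0$, $d\ne2$ and the $M_v$ are PL, then \[\actdim G\le(m+1)(d+1)-1.\]
\end{enumerate}
So, if $d\neq2$ and the $M_v$ are PL, then $\actdim G=(m+1)(d+1)$ if and only if $\rH_d(L;\zz_2)\ne0$.
\end{thmB}

The lower bounds have the following consequence.

\begin{thmC}[cf.\ Section \ref{s:appl}]
The Action Dimension Conjecture holds for
\begin{enumerate}[\upshape (i)]
\item every Artin group satisfying the $K(\pi,1)$-Conjecture, in particular every RAAG;
\item every graph product of fundamental groups of closed aspherical manifolds $M_v$, of any positive dimensions, provided $b_i^{(2)}(\pi_1M_v)=0$ for all $i>\frac12\dim M_v$.
\end{enumerate}
\end{thmC}

The proofs rest on two ideas.
\begin{enumerate}[\upshape (I)]
\item (\emph{Thickenings}). The construction of \cite{dls} ends by coning off a copy of $L$. We show that the obstruction to doing this can be multiplied by any odd integer, so odd torsion in $H^d(L;\zz)$ is harmless. This plays the role of the fact, used in \cite{ados} and explained in \cite[\S2]{anp}, that the integral van Kampen obstruction has order two.
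\item (\emph{Obstructors}). The obstructor cycles of \cite{ados,dls} are built from a cycle of $L$ and one of its simplices. We replace the simplex by a \emph{cocycle}. The resulting chain is not yet a cycle, but its boundary is supported over sets of vertices that are not simplices. The flag condition lets us cancel these errors one at a time.
\end{enumerate}

Section \ref{s:groups} recalls the groups and their classifying spaces. The upper bounds are proved in Section \ref{s:thick} and the lower bounds in Section \ref{s:obs}. Section \ref{s:appl} contains the applications, and Section \ref{s:q} lists what remains open. References to \cite{ados,dh,dls} use the numbering of the arXiv versions.

\section{The groups and their classifying spaces}\label{s:groups}

Let $V$ be the vertex set of $L$. We identify a simplex with its vertex set, and $\cs(L)$ denotes the set of simplices, including $\emptyset$. Let $K_v$ be the closed star of $v$ in the barycentric subdivision of $L$, and for $\gs\ne\emptyset$ put $K_\gs=\bigcap_{v\in\gs}K_v$. This set is nonempty exactly when $\gs$ is a simplex, and $\dim K_\gs\le d+1-|\gs|$. For a $d$-simplex $\gD$, the set $K_\gD$ is the barycenter $b_\gD$.

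\subsection{Graph products}
Suppose $L$ is flag. For $v\in V$, let $M_v$ be a closed aspherical manifold of dimension $m_v\ge1$, with basepoint $*$ and fundamental group $G_v$. Put $M_\gs=\prod_{v\in\gs}M_v$ and $G_\gs=\prod_{v\in\gs}G_v$. For $I\subseteq V$ put $m(I)=\sum_{v\in I}m_v$. The \emph{graph product} $G$ is the direct limit of the $G_\gs$, $\gs\in\cs(L)$. The union $\bigcup M_\gs\subseteq\prod_VM_v$ is a model for $BG$, and so is the \emph{aspherical realization}
\begin{equation}\label{e:X}
X=X^o\cup_L\cone L,\qquad X^o=\bigcup_{\gs\ne\emptyset}K_\gs\times M_\gs ,
\end{equation}
where $L$ is identified with $L\times *$ (see \cite[\S1]{dls}).

\subsection{Artin groups}
The nerve $L$ of an Artin group $A$ has one simplex $\gs$ for each spherical special subgroup $A_\gs$. The Salvetti complex is homotopy equivalent to an aspherical realization $X=X^o\cup_L\cone L$. It is defined as in \eqref{e:X}, with $M_\gs$ replaced by the Salvetti complex of $A_\gs$, which has dimension $|\gs|$. Thus $\dim X=d+1$. We use two known results.

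\begin{Prop}[{\cite[Lemmas 1.9, 2.4, 2.6]{dh}}]\label{p:dh}
There are a flag subdivision $L_\oslash$ of $L$ and a homomorphism from the RAAG $A_{L_\oslash}$ to $A$ which is injective on the union of the free abelian subgroups $\zz^\ga$, $\ga\in\cs(L_\oslash)$.
\end{Prop}

\begin{Prop}[{\cite[\S\S2.3, 3.2, 3.3]{dls}}]\label{p:dls}
There are PL manifolds $M^o$ and $M$, of dimensions $2d+1$ and $2d+2$, with $M^o\times[0,1]\subset M$, such that the inclusion $M^o\to M$ is homotopy equivalent to the inclusion $X^o\to X$.
\end{Prop}

Here $M^o$ is obtained by gluing the spherical hyperplane complements modulo their reflection groups over the nonempty simplices of $L$. The manifold $M$ is obtained by gluing their products with $[0,1]$ over all of $\cs(L)$. The EDCE hypothesis is not used in these constructions.

\section{Thickenings}\label{s:thick}

We work in the PL category and use two standard theorems.
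\begin{itemize}
\item[(S)] (Stallings \cite{stallings}; see also \cite{wall66}). Let $f$ be a $(2k-N+1)$-connected map from a finite $k$-complex to an $N$-manifold, with $k\le N-3$. Then $f$ is homotopic to a homotopy equivalence onto a subpolyhedron of dimension $\le k$.
\item[(W)] (Wall \cite{wall66}). A thickening of a finite $k$-complex of dimension at least $\max(2k+1,6)$ is determined by its stable tangent bundle.
\end{itemize}
If $d\le1$ and $\rH_d(L;\zz_2)=0$, then $L$ is a forest. It is therefore flag and EDCE, and Theorems A(ii) and B(ii) are proved in \cite{dls}. So in this section we assume that $d\ge3$ and $H_d(L;\zz_2)=0$. The order $\gk$ of $H^d(L;\zz)$ is then finite and odd.

\subsection{Artin groups}

\begin{Prop}\label{p:odd}
Let $X$ be a finite connected complex of dimension $n\ge4$, let $X^o$ be a subcomplex, and put $\Lambda=\zz[\pi_1X]$. Suppose that
\begin{enumerate}[\upshape (a)]
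\item $X^o$ is homotopy equivalent to a $(2n-1)$-manifold $M^o$ whose stable tangent bundle is pulled back from a bundle $\xi$ over $X$;
\item $H^n(X,X^o;\Lambda)$ is annihilated by an odd integer $\gk$.
\end{enumerate}
Then $X$ is homotopy equivalent to a compact $(2n-1)$-manifold.
\end{Prop}

\begin{proof}
\emph{Step 1: handles.} By (S), applied to each component, we may assume that $M^o$ is a handlebody with handles of index $\le n$. We realize the cells of $X-X^o$ of dimension $<n$ by further handles, in order of increasing dimension. This is possible because at each stage the handlebody is $(n-2)$-connected relative to its boundary. So the attaching spheres can be pushed into the boundary, where they embed by general position. We frame them so that the identification of the stable tangent bundle with $\xi$ extends \cite[Theorem 1.1]{wall}.

Call the result $P$. After reordering the handles, $P$ is obtained by attaching $n$-handles to a connected handlebody $Y$ whose handles have index $<n$. Up to homotopy equivalence, $X$ is obtained from $P$ by attaching $n$-cells to $Y$.

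The module $C=\pi_n(X,Y)$ of $n$-chains is free over $\Lambda$. It has a basis $e_1,\dots,e_l$ in which the $n$-handles of $P$ come first and the remaining cells, which we call \emph{new}, come last. Let $B\subseteq\Hom_\Lambda(C,\Lambda)$ be the module of coboundaries. If $e_j$ is new, the dual cochain $e_j^*$ vanishes on $P$, so its class comes from $H^n(X,X^o;\Lambda)$. Hence
\begin{equation}\label{e:new}
\gk e_j^*\in B\qquad\text{whenever $e_j$ is new.}
\end{equation}

\emph{Step 2: the obstruction.} The pair $(Y,\partial Y)$ is $(n-1)$-connected. So $D=\pi_n(X,\partial Y)$ maps onto $C$, and the kernel $D_0$ is generated by the cocores of the $(n-1)$-handles. By \cite[Theorems 1.1 and 5.2]{wall}, each element of $D$ determines a regular homotopy class of framed immersions $S^{n-1}\to\partial Y$. Intersections and self-intersections define a $(-1)^{n-1}$-quadratic form $(\lambda,\mu)$ on $D$. This form vanishes on $D_0$, since the belt spheres are disjointly embedded and their framings extend over the cocores.

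A splitting $s:C\to D$ pulls $(\lambda,\mu)$ back to a quadratic form $q_s$ on $C$. Suppose $q_s=0$. Since $n-1\ge3$, the Whitney trick represents the $s(e_i)$ by disjoint framed embeddings. Attaching $n$-handles to $Y$ along them gives a manifold homotopy equivalent to $X$. So it suffices to find $s$ with $q_s=0$.

As usual, a quadratic form on $C$ is the class $[\psi]$ of a sesquilinear form $\psi$, modulo forms $\chi-(-1)^{n-1}\chi^*$. Its associated hermitian form is $\psi+(-1)^{n-1}\psi^*$, whose class is $2[\psi]$. For a homomorphism $t:C\to D_0$ we have
\[
q_{s+t}=q_s+[\psi_t],\qquad\text{where }\ \psi_t(x,y)=\lambda(tx,sy).
\]
Intersection numbers with belt spheres are the incidence numbers of the cellular chain complex. So $\psi_t$ does not depend on $s$, and the forms $\psi_t$ are exactly the sesquilinear forms $\psi$ with $\psi(e_i,\cdot)\in B$ for all $i$. Their classes form a group $\ci$. The class $\bar q$ of $q_s$ modulo $\ci$ is independent of $s$, and we must show that $\bar q=0$.

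\emph{Step 3: $\gk\bar q=0$.} Choose $s$ to send each $n$-handle of $P$ to the class of its core. Then $q_s$ vanishes on the span of these handles. Write $q_s=[\psi]$ with the matrix $\psi(e_i,e_j)$ upper triangular and zero on this span. Each $\psi(e_i,\cdot)$ is then a linear combination of the $e_j^*$ with $e_j$ new. By \eqref{e:new}, $\gk q_s\in\ci$.

\emph{Step 4: $2\bar q=0$.} An $(n-1)$-dimensional spine of $Y$ can be deformed into $\partial Y$, and the resulting map is an isomorphism on $\pi_1$. By (S), $\partial Y$ contains a polyhedron of dimension $\le n-1$ whose inclusion into $Y$ is a homotopy equivalence. Let $Y_0$ be its regular neighborhood in $\partial Y$, and let $Y_1$ be the closure of $\partial Y-Y_0$. The polyhedron has codimension $\ge3$ in $\partial Y$, so $\pi_1Y_1=\pi_1Y$. By duality,
\[
H_*(Y,Y_1;\Lambda)\cong H^{2n-1-*}(Y,Y_0;\Lambda)=0.
\]
So $Y_1\to Y$ is also a homotopy equivalence.

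The isomorphisms $C\cong\pi_n(X,Y_i)$ give splittings $s_0$ and $s_1$. Their spheres lie in the disjoint interiors of $Y_0$ and $Y_1$, so $\lambda(s_1x,s_0y)=0$ for all $x,y$. For $t=s_0-s_1$ this gives $\psi_t(x,y)=\lambda(s_0x,s_0y)$. Hence $2q_{s_0}=[\psi_t]\in\ci$.

Since $\gk$ is odd, $\bar q=0$.
\end{proof}

\begin{Theorem}\label{t:artin}
If $d\ge3$ and $H_d(L;\zz_2)=0$, then the Salvetti complex of $A$ is homotopy equivalent to a compact $(2d+1)$-manifold.
\end{Theorem}

\begin{proof}
Apply Proposition \ref{p:odd} with $n=d+1$. Hypothesis (a) holds by Proposition \ref{p:dls}, with $\xi$ the tangent bundle of $M$. Hypothesis (b) holds because
\[
H^n(X,X^o;\Lambda)=H^n(\cone L,L;\zz)\otimes\Lambda=H^d(L;\zz)\otimes\Lambda.\qedhere
\]
\end{proof}

\subsection{Almost embeddings of odd degree}

For graph products with $m\ge2$, the classifying space is far above the middle dimension of the manifold we want, so Proposition \ref{p:odd} does not apply. We insert the odd multiple directly, using the next lemma. For $d=3$ the lemma also follows from work of Alkin and Miroshnikov \cite{am}.

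\begin{lemma}\label{l:almost}
For $d\ge3$ and $\gk$ odd, there is a PL map $h:\partial\gD^d\to\partial\gD^d$ of degree $\gk$ under which disjoint faces have disjoint images.
\end{lemma}

\begin{proof}
First let $d=3$. Triangulate $\rr^2$ by the lines on which $x$, $y$ or $x-y$ is an integer. The quotient by the group of maps $z\mapsto\pm z+2a$, $a\in\zz^2$, is $\partial\gD^3$. The map $(x,y)\mapsto(\gk x,y)$ descends to a map $h$ of degree $\gk$ which fixes the four vertices.

Two opposite edges are the loci on which one of $x$, $y$, $x-y$ is, respectively, even and odd. Their images lie in the loci on which $x$, $y$ or $x-\gk y$ is, respectively, even and odd. These loci are disjoint.

A triangle of $\rr^2$ has one horizontal side. The only lattice points in its image are those on the image of this side and the image of the third vertex. So $h$ maps each triangle of $\partial\gD^3$ off the opposite vertex. This proves the case $d=3$.

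For the inductive step, regard $\partial\gD^{d+1}=(a*\partial\gD^d)\cup\gD^d$ as a suspension of $\partial\gD^d$, and suspend $h$. The image of a face $a*\gs$ meets $\gD^d$ exactly in $h(\gs)$. The only face disjoint from $\gD^d$ is $a$. So disjoint faces still have disjoint images.
\end{proof}

\subsection{Graph products}

When $m=1$ the graph product is a RAAG, and Theorem B(ii) is the result of \cite{ados}. The remaining case is the following.

\begin{Theorem}\label{t:gp}
Suppose each $M_v$ is a PL manifold of dimension $m\ge2$. If $d\ge3$ and $H_d(L;\zz_2)=0$, then $BG$ is homotopy equivalent to a compact manifold of dimension $N=m(d+1)+d$.
\end{Theorem}

\begin{proof}
Let $J$ be the union of $L$ and the cone on its $1$-skeleton. Then $J$ is simply connected, its $d$-cells are the $d$-simplices of $L$, and $H^d(J;\zz)=H^d(L;\zz)$. Put
\begin{align*}
X^+&=\{(t,y)\in J\times\textstyle\prod_V M_v\mid y_v=*\text{ unless }t\in K_v\},\\
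X^+_\varepsilon&=\{(t,x)\in J\times\textstyle\prod_V[-\varepsilon,\varepsilon]^m\mid x_v=0\text{ unless }t\in K_v\}.
\end{align*}
By \eqref{e:X}, $X^+\cup_J\cone J$ is a model for $BG$. We will embed $X^+_\varepsilon$ in $\rr^N$, use this to embed $X^+$ in an $N$-manifold, and then cone off $J$.

\emph{Step 1: embedding $X^+_\varepsilon$.} Choose generic linear maps $a_v:\rr^m\to\rr^N$. For $\rho\in\cs(L)$, the sum of the $a_v$ with $v\in\rho$ is injective. Let $\Pi_\rho$ be its image.

Let $\gD$ be a $d$-simplex. Then $\rr^N/\Pi_\gD\cong\rr^d$. The link of $b_\gD$ can be identified with the boundary of a $d$-simplex whose faces are its intersections with the sets $K_\gs$, $\emptyset\ne\gs\subsetneq\gD$. The faces given by $\gs$ and $\gs'$ are disjoint exactly when $\gs\cup\gs'=\gD$.

Choose a PL map $g:J\to\rr^N$ such that, near each $b_\gD$, the map $g-g(b_\gD)$ is the cone on $h$ modulo $\Pi_\gD$. Here $h$ comes from Lemma \ref{l:almost}, and its target surrounds the origin of $\rr^d$. Triangulate $J$ so that the $K_v$ are subcomplexes and $g$ is linear on simplices. Then the following holds.
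\begin{enumerate}[\upshape (1)]
\item Modulo $\Pi_\gD$, the map $g-g(b_\gD)$ has no zero on the link of $b_\gD$. Its radial projection to $S^{d-1}$ has degree $\pm\gk$ and sends disjoint faces to disjoint sets.
\end{enumerate}
This is an open condition on the images of the vertices. So after a perturbation we may assume in addition:
\begin{enumerate}[\upshape (1)]\setcounter{enumi}{1}
\item For every $\rho\in\cs(L)$, the images of the vertices of $J$ in $\rr^N/\Pi_\rho$ are in general position.
\end{enumerate}

We claim that $F(t,x)=g(t)+\sum_v a_v(x_v)$ is injective on $X^+_\varepsilon$ for small $\varepsilon$. Suppose $F(t,x)=F(t',x')$. Let $\eta,\eta'$ be the simplices of $J$ containing $t,t'$ in their interiors. Put $\gs=\{v\mid\eta\subseteq K_v\}$, and define $\gs'$ from $\eta'$ in the same way.

Since $N>2d$, condition (2) for $\rho=\emptyset$ shows that disjoint simplices have disjoint images under $g$. So for small $\varepsilon$, $\eta$ and $\eta'$ must meet. Then $\rho=\gs\cup\gs'$ belongs to $\cs(L)$, and $g(t)\equiv g(t')$ modulo $\Pi_\rho$. Put $\ell=d+1-|\rho|$. If $\ell\ge1$, then, because $m\ge2$,
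\[
\dim\eta+\dim\eta'\le2(d+1)-|\rho|=d+1+\ell\le d+m\ell=\dim(\rr^N/\Pi_\rho).
\]
By (2), the vertices of $\eta\cup\eta'$ have affinely independent images modulo $\Pi_\rho$, so $t=t'$. If $\ell=0$, then $\rho$ is a $d$-simplex $\gD$ and $\eta\cap\eta'=\{b_\gD\}$. In this case (1) gives $t=t'=b_\gD$. In both cases $x=x'$ follows, which proves the claim.

\emph{Step 2: embedding $X^+$.} Let $\chi:\rr^N\to(\rr^m)^V$ be a PL map with $\chi(F(t,x))=x$. Choose PL maps $f_v:M_v\to(-\varepsilon,\varepsilon)^m$, each taking some open set $O_v$ homeomorphically onto a neighborhood of $0$, and let $f$ be their product.

A generic fiber of a PL map from a manifold to Euclidean space is a PL manifold of the expected dimension. Apply this to $(z,y)\mapsto\chi(z)-f(y)$, with $z$ in a large open cube containing the image of $F$. After adding small generic constants to the $f_v$, we conclude that
\[
\widehat M=\{(z,y)\mid\chi(z)=f(y)\}
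\]
is a PL $N$-manifold. Take the basepoint of $M_v$ to be the zero of $f_v$ in $O_v$. Then
\[
(t,y)\longmapsto\bigl(F(t,f(y)),\,y\bigr)
\]
is a PL embedding of $X^+$ in $\widehat M$. Let $P$ be a regular neighborhood of $X^+$.

At points with $y=*$, the projection $\widehat M\to\rr^N$ is a local PL homeomorphism. So the tangent bundle of $P$ is trivial over $J$. Moreover, near $(b_\gD,*)$ this projection is a chart which takes $b_\gD\times M_\gD$ to $g(b_\gD)+\Pi_\gD$ and restricts to $g$ on $J$.

\emph{Step 3: pushing $J$ into $\partial P$.} Let $\Sigma$ be the union of the disjoint submanifolds $b_\gD\times M_\gD$. It has codimension $d$ in $P$, so $(P,P-\Sigma)$ is $(d-1)$-connected. Also, $J$ meets $\Sigma$ only at the points $b_\gD$. The only obstruction to deforming $J$ into $P-\Sigma$ therefore lies in
\[
H^d(J;\Theta)=H^d(L;\zz)\otimes\Theta,\qquad\Theta=\pi_d(P,P-\Sigma).
\]
The coefficients are constant because $J$ is simply connected.

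The value of the obstruction cocycle on $\gD$ is represented by a small disk about $b_\gD$ in $\gD$. By (1), it is $\pm\gk$ times the image of a generator of $\pi_d(\rr^N,\rr^N-\Pi_\gD)\cong\zz$. So the cocycle is divisible by $\gk$. Since $\gk$ annihilates $H^d(L;\zz)$, the obstruction vanishes.

The polyhedron $X^+-\Sigma$ has dimension at most $md+1$, and $d+(md+1)<N$. So general position moves $J$ off all of $X^+$, and hence into $\partial P$.

\emph{Step 4: the cone.} Since $N-1\ge2d+1$, we may assume that $J$ is embedded in $\partial P$. Its regular neighborhood there is stably parallelizable. By (W), it is homeomorphic to a regular neighborhood of $J$ in $S^{N-1}$. Glue the disk $D^N$ to $P$ along these neighborhoods. The resulting manifold is homotopy equivalent to $X^+\cup_J\cone J$.
\end{proof}

\section{Obstructors}\label{s:obs}

In this section $L$ is flag and all chains have coefficients in $\zz_2$. The manifolds $M_v$ are topological, and their dimensions $m_v$ may vary. As in \cite{dls}, $O_mL$ denotes the union, over the simplices $\gs$ of $L$, of the joins of $(m-1)$-spheres indexed by the vertices of $\gs$. Thus $O_1L$ is the octahedralization of $L$. Our main results are the following.

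\begin{Theorem}\label{t:vk}
If $k\ge0$ and $\rH_k(L;\zz_2)\ne0$, then $\vk^{(m+1)(k+1)-2}(O_mL)\ne0$. In particular, $\vk^{2k}(O_1L)\ne0$.
\end{Theorem}

\begin{Theorem}\label{t:lower}
Let $\Phi:G\to\Gamma$ be a homomorphism which is injective on the union of the subgroups $G_\gt$, $\gt\in\cs(L)$. Let $\gs\in\cs(L)$, $k\ge0$ and $m\ge1$. Suppose that $\rH_k(\Lk\gs;\zz_2)\ne0$ and that $m_v\ge m$ for every vertex $v$ of $\Lk\gs$. Then
\[
\actdim\Gamma\ge m(\gs)+(m+1)(k+1).
\]
\end{Theorem}

Taking $\Phi$ to be the identity gives Theorem B(i). Taking the homomorphism of Proposition \ref{p:dh}, with $\gs=\emptyset$ and $m=1$, gives Theorem A(i).

\subsection{A model for the configuration space}

Let $T$ generate a group of order two. Our chain complexes carry an action of $T$ and an invariant augmentation $\epsilon$. A \emph{morphism} is an equivariant chain map preserving $\epsilon$. Let $R$ be the chain complex of $S^\infty$. Thus $R_i$ has basis $e_i,Te_i$, and $\partial e_i=(1+T)e_{i-1}$.

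A free complex $C$ has a morphism to $R$, unique up to equivariant homotopy. Let $w^n\in H^n(C/T)$ be the pullback of the cochain taking the value $1$ on $e_n$. These classes are natural under morphisms. For the singular complex of a free $T$-space they are the powers of the first Stiefel--Whitney class of the double cover. By definition, $\vk^n(K)$ is the class $w^n$ of the space $\conf(K)$ of ordered pairs of distinct points of $K$.

Let $\triangle$ be a triangle with vertices $o,p,q$, and let $T$ act by the reflection exchanging $p$ and $q$. A cell of $\triangle^V$ is a choice of a face of $\triangle$ for each $v\in V$. We record it as a triple $(\ga,\gb,I)$ of subsets of $V$:
\begin{itemize}
\item $v\in\ga$ if the chosen face contains $p$;
\item $v\in\gb$ if it contains $q$;
\item $v\in I$ if it does not contain $o$.
\end{itemize}
The triples that occur are those with $I\subseteq\ga\cup\gb$. Any other triple is read as $0$. The cell $(\ga,\gb,I)$ has dimension $|\ga|+|\gb|-|I|$, and $T$ takes it to $(\gb,\ga,I)$. Its boundary is
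\begin{equation}\label{e:bdry}
\sum_{v\in\ga}(\ga-v,\gb,I)+\sum_{v\in\gb}(\ga,\gb-v,I)+\sum_{v\notin I}(\ga,\gb,I\cup v).
\end{equation}

Let $Q(L)$ be the complex spanned by the cells with $\ga,\gb\in\cs(L)$. Define $\ca\subset R\otimes Q(L)$ to be the span of the subspaces
\[
R_i\otimes(\ga,\gb,I),\qquad i<m(I).
\]
By \eqref{e:bdry} it is a subcomplex, and it is free.

To see what $\ca$ models, suppose the universal cover of $M_v$ is $\rr^{m_v}$. A unit vector $u\in\rr^{m_v}$ and a point $(1-a-b)o+ap+bq$ of $\triangle$ determine the pair of points $(au,-bu)$. So $\ga$ and $\gb$ record the supports of two points of $\prod\rr^{m_v}$, and $I$ records the coordinates in which they are far apart.

\begin{Prop}\label{p:cycle}
Let $\gs$, $k$ and $m$ be as in Theorem \ref{t:lower}, and put $n=m(\gs)+(m+1)(k+1)-1$. Then $w^n\ne0$ in $H^n(\ca/T)$.
\end{Prop}

This is proved in Subsection \ref{ss:cycle}. We first deduce the two theorems from it.

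\subsection{Sheets}

Let $E_v$ be the universal cover of $M_v$, with a basepoint $*$ and a proper $G_v$-invariant metric. For $\gt\in\cs(L)$, the \emph{sheet} $E_\gt$ is $\prod_{v\in\gt}E_v$. Let $E\subseteq\prod_VE_v$ be the union of the sheets. Put
\begin{align*}
U_v(r)&=\{(x,y)\in E_v\times E_v\mid\dist(x,y)>r\},\\
U(r)&=\{(x,y)\in E\times E\mid(x_v,y_v)\in U_v(r)\text{ for some }v\}.
\end{align*}
We write $C(\cdot)$ for cellular chains and $S(\cdot)$ for singular chains. The next lemma is a form of the coarse Alexander duality used in \cite{yoon} and \cite[\S4.3]{dls}.

\begin{lemma}\label{l:duality}
For each $r\ge0$ there is $r'\ge r$ with the following property. The image of $\rH_i(U_v(r'))\to\rH_i(U_v(r))$ is zero for $i\ne m_v-1$. For $i=m_v-1$ it is generated by a cycle in $U_v(r)\cap(E_v\times*)$.
\end{lemma}

\begin{proof}
Let $N(r)=(E_v\times E_v)-U_v(r)$. Alexander duality gives natural isomorphisms
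\[
\rH_i(U_v(r))\cong\check H_c^{2m_v-i-1}(N(r)).
\]
The diagonal action of $G_v$ on $N(r)$ is free, proper and cocompact. Since $E_v$ is contractible, the inclusion of $N(r)$ in $E_v\times E_v$ is equivariantly homotopic to the map $(x,y)\mapsto(y,y)$. By cocompactness, the homotopy is proper and takes place in some $N(r')$. So the restriction $\check H^*_c(N(r'))\to\check H^*_c(N(r))$ factors through $H_c^*(E_v)$, which is $\zz_2$ in degree $m_v$ and zero otherwise. The image in question therefore has rank at most one, and it is zero unless $i=m_v-1$.

Let $Z$ be the closed $r'$-ball about $*$. The boundary of the fundamental class of $(E_v,E_v-Z)$ is a cycle in $(E_v-Z)\times*\subset U_v(r')$. It links the diagonal once, so it is nonzero in $U_v(0)$, and hence in $U_v(r)$. It therefore generates the image.
\end{proof}

\begin{lemma}\label{l:vertex}
For each $r$ there is a morphism $F_v:R\otimes C(\triangle)\to S(E_v\times E_v)$ such that
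\begin{enumerate}[\upshape (a)]
\item $R\otimes C(op)$ maps into $S(E_v\times*)$, and $R\otimes C(oq)$ maps into $S(*\times E_v)$;
\item $R_i\otimes C(pq)$ maps into $S(U_v(r))$ for $i<m_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $l=m_v$. Choose $x\in E_v$ very far from $*$, and put $\gamma_0=(x,*)$. Applying Lemma \ref{l:duality} $l$ times, with decreasing radii, we find $i$-chains $\gamma_i$ in $U_v(r)$, $1\le i\le l$, with
\[
\partial\gamma_i=(1+T)\gamma_{i-1}\quad(i<l),\qquad\partial\gamma_l=(1+T)\gamma_{l-1}+\zeta .
\]
Here $\zeta$ is a reduced $(l-1)$-cycle in $U_v(r)\cap(E_v\times*)$.

For $i<l$ put $F_v(e_i\otimes pq)=\gamma_{i+1}$. Put $F_v(e_0\otimes p)=\gamma_0$ and $F_v(e_0\otimes q)=T\gamma_0$, and for $0<i<l$ send $e_i\otimes p$ and $e_i\otimes q$ to $0$. Finally, add $\zeta$ to the value on $e_{l-1}\otimes p$, and extend equivariantly. The displayed equations show that this defines a morphism on $R_{<l}\otimes C(pq)$.

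Assign the space $*\times*$ to the face $o$, the space $E_v\times*$ to $p$ and $op$, the space $*\times E_v$ to $q$ and $oq$, and $E_v\times E_v$ to the two remaining faces. This is an equivariant acyclic carrier on the free complex $R\otimes C(\triangle)$. It carries the morphism already defined, which therefore extends.
\end{proof}

\begin{Prop}\label{p:sheets}
For each $r$ there is a morphism $\ca\to S(U(r))$.
\end{Prop}

\begin{proof}
Choose a morphism $R\to R^{\otimes V}$. Together with the $F_v$ and the cross product, it gives a morphism
\[
R\otimes Q(L)\to\bigotimes_{v\in V}\bigl(R\otimes C(\triangle)\bigr)\to\bigotimes_{v\in V}S(E_v\times E_v)\to S\Bigl(\prod_V E_v\times\prod_V E_v\Bigr).
\]
By (a), the image of $R_i\otimes(\ga,\gb,I)$ is supported in $E_\ga\times E_\gb$. An element of $R_i$ maps to a sum of tensors whose factors have degrees $i_v$ with $\sum i_v=i$. If $i<m(I)$, then each such tensor has $i_v<m_v$ for some $v\in I$. By (b), its contribution is supported in $U(r)$.
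\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lower}]
Let $n$ be as in Proposition \ref{p:cycle}. By Propositions \ref{p:cycle} and \ref{p:sheets}, $w^n$ is nonzero on $U(r)/T$ for every $r$.

Suppose $\Gamma$ acts properly on a contractible $N$-manifold $Z$. Passing to the interior, we may assume $\partial Z=\emptyset$. There is a $\Phi$-equivariant map from the universal cover of $\bigcup M_\gt$ to $Z$. The sheets lift to this cover through a common basepoint. So we get a map $f:E\to Z$ which is $G_\gt$-equivariant on each $E_\gt$.

We claim that $f\times f$ maps some $U(r)$ into $\conf(Z)$. Choose a compact set $E_0\subset E$ with $G_\gt(E_0\cap E_\gt)=E_\gt$ for all $\gt$. Suppose $f(x)=f(y)$, and write $x=ax_0$ and $y=by_0$ with $a\in G_\ga$, $b\in G_\gb$ and $x_0,y_0\in E_0$. By properness, $\Phi(b^{-1}a)$ lies in a fixed finite set.

For given $\ga$ and $\gb$, the element $\Phi(b^{-1}a)$ determines $b^{-1}a$. Indeed, if $\Phi(b^{-1}a)=\Phi(b_1^{-1}a_1)$, then $\Phi(b_1b^{-1})=\Phi(a_1a^{-1})$. The hypothesis on $\Phi$ gives $b_1b^{-1}=a_1a^{-1}$, that is, $b^{-1}a=b_1^{-1}a_1$. So $b^{-1}a$ lies in a fixed finite subset of $G$. Projecting to $G_v$ bounds $\dist(x_v,y_v)$ for each $v$, which proves the claim.

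It follows that $\vk^n(Z)\ne0$. On the other hand, $\conf(Z)$ has the homology of $S^{N-1}$. By the Gysin sequence, multiplication by $w$ is injective on $H^i(\conf(Z)/T)$ for $i\ge N$. As this space is finite dimensional, $\vk^i(Z)=0$ for $i\ge N$. Hence $N\ge n+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:vk}]
Take each $M_v$ to be the $m$-torus, and put $n=(m+1)(k+1)-1$. Then $E$ is the open cone on $O_mL$. By Propositions \ref{p:cycle} and \ref{p:sheets}, $\vk^n(E)\ne0$.

Cover $\conf(E)$ by two invariant open sets. The first consists of the pairs with $|x|\ne|y|$, and it maps equivariantly to $S^0$. The second consists of the pairs of nonzero points with different directions, and it maps equivariantly to $\conf(O_mL)$. Thus $w$ vanishes over the first set. If $\vk^{n-1}(O_mL)$ were zero, then $w^{n-1}$ would vanish over the second, and $w^n$ would vanish over their union. So $\vk^{n-1}(O_mL)\neq0$.
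\end{proof}

\subsection{Proof of Proposition \ref{p:cycle}}\label{ss:cycle}

\begin{lemma}\label{l:chains}
Suppose $k\ge0$ and $\rH_k(L;\zz_2)\ne0$, and put $j=k+1$. There are chains $c_i\in Q(L)$ of dimension $j-i$, for $0\le i\le j$, such that
\begin{enumerate}[\upshape (a)]
\item $Tc_0=c_0$, and $\partial c_i=(1+T)c_{i+1}$ for $i<j$;
\item every cell $(\ga,\gb,I)$ of $c_i$ has $|I|\ge j+i$;
\item $\epsilon(c_j)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The first chain.} Choose a reduced $k$-cycle $z=\sum z_\ga\ga$ and a $k$-cocycle $\varphi$ of $L$ with $\varphi(z)=1$. Extend $\varphi$ by zero to a cochain on the full simplex spanned by $V$. Its coboundary $\delta\varphi$ in that simplex is supported on sets of $j+1$ vertices which are \emph{not} simplices of $L$. Define
\[
c_0=\sum_{\ga,\gb,I}z_\ga z_\gb\,\varphi(I)\,(\ga,\gb,I).
\]
This chain is invariant and has dimension $j$. Since $\partial z=0$, formula \eqref{e:bdry} gives
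\[
\partial c_0=\sum_{\ga,\gb,I}z_\ga z_\gb\,\delta\varphi(I)\,(\ga,\gb,I).
\]
(If $k=d$ and $\varphi$ is dual to a single simplex, then $c_0$ consists of the pairs of simplices of $z$ which cover that simplex. This is the pattern of the cycles in \cite{ados,dls}.)

\emph{The corrections.} Let $Q^s$ be the span of the cells with $I\notin\cs(L)$ and $|I|\ge s$. It is a subcomplex, and $\partial c_0\in Q^{j+1}$.

Since $L$ is flag, each $I\notin\cs(L)$ contains two distinct vertices not joined by an edge. Fix one such vertex $v(I)$ for each $I$. In any cell $(\ga,\gb,I)$, the vertex $v(I)$ lies in exactly one of $\ga$ and $\gb$, because a vertex of $\ga\cap\gb$ is joined to every other vertex of $\ga\cup\gb$. Let $\theta:Q^s\to Q^s$ be the linear map which fixes the cells with $v(I)\in\ga$ and kills the others. Then
\[
\theta+T\theta T=1\quad\text{on }Q^s,\qquad(\partial\theta+\theta\partial)(Q^s)\subseteq Q^{s+1}.
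\]
The second formula holds because passing to a face with the same $I$ does not change which of $\ga$, $\gb$ contains $v(I)$.

If $y\in Q^s$ is an invariant cycle, these formulas show that $y=(1+T)\theta y$ and that $\partial\theta y$ is an invariant cycle in $Q^{s+1}$. So the recursion
\[
c_{i+1}=\theta\,\partial c_i
\]
defines chains with $c_i\in Q^{j+i}$ for $i\ge1$. They satisfy (a) and (b).

\emph{The augmentation.} Let $Q'$ be the span of the cells with $I\not\subseteq\ga\cap\gb$. It is a subcomplex containing every $Q^s$. It is free, because $\ga\neq\gb$ for each of its cells.

In every cell of $c_0$ the sets $\ga$, $\gb$ and $I$ each have $j$ elements. So the only cells of $c_0$ outside $Q'$ are the cubes $c_0^\ga=(\ga,\ga,\ga)$, which occur with coefficient $z_\ga\varphi(\ga)$. The boundary of such a cube is a $(j-1)$-sphere in $Q'$ on which $T$ acts antipodally. Choose a morphism from $R_{<j}$ to the chain complex of this sphere. It has odd degree, by naturality of $w^{j-1}$. For $1\le i\le j$ let $c_i^\ga$ be the image of $e_{j-i}$. Then the chains $c_i^\ga$ satisfy (a), and $\epsilon(c_j^\ga)=1$.

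The chains
\[
c_i'=c_i+\sum_\ga z_\ga\varphi(\ga)\,c_i^\ga
\]
therefore satisfy (a) and all lie in $Q'$. Every invariant chain in a free complex is in the image of $1+T$. So we can choose $b_0,\dots,b_j\in Q'$ successively with
\[
c_0'=(1+T)b_0,\qquad c'_i+\partial b_{i-1}=(1+T)b_i ,
\]
the left side of each equation being invariant by (a) and the previous equation. The last equation gives $\epsilon(c_j')=0$. Hence
\[
\epsilon(c_j)=\sum_\ga z_\ga\varphi(\ga)=\varphi(z)=1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cycle}]
Apply Lemma \ref{l:chains} to the flag complex $\Lk\gs$. Let $\ca'\subset R\otimes Q(\Lk\gs)$ be the subcomplex spanned by the $R_i\otimes(\ga,\gb,I)$ with $i<m(\gs)+m(I)$. Consider the $n$-chain
\[
\Omega=\sum_{i=0}^je_{n-j+i}\otimes c_i .
\]
It lies in $\ca'$ by (b), since
\[
n-j+i=m(\gs)+mj-1+i<m(\gs)+m(j+i).
\]
Modulo $T$, the boundary of $e_a\otimes c$ is $e_{a-1}\otimes(1+T)c+e_a\otimes\partial c$, where $e_{-1}=0$. So (a) shows that $\Omega$ is a cycle in $\ca'/T$. By (c), the morphism $1\otimes\epsilon:\ca'\to R$ takes $\Omega$ to $e_n$. Thus $w^n\ne0$ on $\ca'/T$.

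If $\gs=\emptyset$, then $\ca'=\ca$ and we are done. In general, let $D$ be the chain complex of the cube $(pq)^\gs$. Then $D\otimes Q(\Lk\gs)$ is a subcomplex of $Q(L)$, and tensoring with a cell of $D$ replaces $I$ by $\gs\cup I$. Since $R\otimes D$ is acyclic, there is a morphism $R\to R\otimes D$. It cannot raise the degree of the factor $R$. So its tensor product with the identity of $Q(\Lk\gs)$ restricts to a morphism $\ca'\to\ca$, and $w^n\ne0$ on $\ca/T$.
\end{proof}

\section{Applications}\label{s:appl}

\subsection{The Action Dimension Conjecture}

Write $\bar b_i$ for the reduced rational Betti numbers, with $\bar b_{-1}(\emptyset)=1$. For a finite complex, $\bar b_k\neq0$ implies that $\rH_k(\,\cdot\,;\zz_2)\ne0$.

\begin{proof}[Proof of Theorem C]
(i) Davis and Leary \cite{dl} showed that the $i^{th}$ $L^2$-Betti number of the universal cover of the Salvetti complex is $\bar b_{i-1}(L)$. When the Salvetti complex is aspherical, this number is $b_i^{(2)}(A)$. If it is nonzero and $i\ge1$, then Theorem A(i) gives $\actdim A\ge2i$.

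(ii) For a graph product of infinite groups, Davis and Okun \cite{do12} showed that
\[
b_l^{(2)}(G)=\sum_{\gs\in\cs(L)}\ \sum_{i+j=l}\bar b_{i-1}(\Lk\gs)\,b_j^{(2)}(G_\gs).
\]
Suppose the term indexed by $\gs,i,j$ is nonzero. The K\"unneth formula and our hypothesis give $2j\le m(\gs)$. We also have $\actdim G\ge m(\gs)+2i$. For $i\ge1$ this is Theorem \ref{t:lower} with $m=1$, and for $i=0$ it holds because $G_\gs$ has cohomological dimension $m(\gs)$. So $\actdim G\ge2l$.
\end{proof}

\subsection{Exact values}

\begin{corollary}\label{c:exact}
Suppose $d\ge3$, $H_d(L;\zz_2)=0$, and $H_{d-1}(\Lk v;\zz_2)\ne0$ for some vertex $v$.
\begin{enumerate}[\upshape (i)]
\item An Artin group with nerve $L$ which satisfies the $K(\pi,1)$-Conjecture has action dimension $2d+1$.
\item If $L$ is flag, a graph product over $L$ of fundamental groups of closed aspherical PL $m$-manifolds has action dimension $(m+1)(d+1)-1$.
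\end{enumerate}
\end{corollary}

\begin{proof}
The upper bounds are Theorems A(ii) and B(ii). The lower bounds follow from Theorem \ref{t:lower} with $\gs=\{v\}$. In (i) we apply it to $L_\oslash$, noting that subdivision does not change the homology of the link of $v$.
\end{proof}

For example, let $L$ be a flag triangulation of the Moore space $S^{d-1}\cup_pD^d$ with a vertex in the open $d$-cell, where $d\ge3$ and $p\ge3$ is odd. Corollary \ref{c:exact} applies to $L$, and hence to every Artin group with this nerve. Since $H^d(L;\zz)=\zz_p$, the complex $L$ is not EDCE, so the upper bounds of \cite{le,dls} do not reach these groups.

\section{Questions}\label{s:q}

Our upper bounds use $d\ge3$ in an essential way, and we do not know if they hold for $d=2$. There is reason to doubt it. Avramidi and Nguyen-Phan \cite{anp} showed that the octahedralization of a fine enough triangulation of $S^1\cup_pD^2$, with $p\ge3$ odd, does not PL embed in $\rr^4$, although its van Kampen obstruction vanishes.

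\begin{Question}
If $L$ is a $2$-dimensional flag complex with $H^2(L;\zz)\ne0$, is $\actdim A_L=6$?
\end{Question}

The proof of Theorem \ref{t:gp} uses the PL structures on the $M_v$, as well as the product structure of the $M_\gs$.

\begin{Question}
Does Theorem B(ii) hold for vertex manifolds with no PL structure? Does it hold for the simple complexes of closed aspherical manifolds defined in \cite[\S3.1]{dls}?
\end{Question}

\end{document}
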